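\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
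\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[The cone conjecture and Tyurin degenerations]{On the cone conjecture for Calabi-Yau 3-folds and 4-folds with a Tyurin degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general fiber of a family of Calabi-Yau 3-folds or 4-folds that degenerates to two rationally connected varieties meeting along an anticanonical divisor. We show that $X$ has finitely many minimal models and satisfies Morrison's cone conjecture for the movable and nef cones. The same holds for the log Calabi-Yau pairs obtained from $X$ as finite quotients. The log Calabi-Yau mirrors of Fano 3-folds studied by J.~Li arise when the two components are equal and their common divisor has trivial normal bundle.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\mathbb{C}$. We write $\Nef(Y)$ and $\Mov(Y)$ for the closed nef and movable cones. A superscript $+$ denotes the convex hull of the rational points of a cone, and a superscript $e$ denotes its effective part. An SQM is a small projective $\QQ$-factorial modification, and $\PsAut$ is the group of birational automorphisms that are isomorphisms in codimension one. A \emph{Calabi-Yau pair} is a projective $\QQ$-factorial klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\QQ0$.

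\begin{conjecture}[The cone conjecture, \cite{M93,K97,T10}]\label{conj}
Let $(Y,\Delta)$ be a Calabi-Yau pair. There is a rational polyhedral fundamental domain for
\begin{enumerate}
\item the action of $\Aut(Y,\Delta)$ on $\Nef^+(Y)$; and
\item the action of $\PsAut(Y,\Delta)$ on $\Mov^+(Y)$.
\end{enumerate}
\end{conjecture}

These are Morrison's cones; Kawamata and Totaro use $\Nef^e$ and $\Mov^e$. Either version implies that the faces of the cones form finitely many orbits.

J.~Li \cite{Li23} considered smooth 3-folds $Y$ with a K3 fibration $f:Y\to\PP^1$ such that $-K_Y=f^*\cO(1)$. She proved that the codimension one faces of $\Mov^e(Y)$ form finitely many orbits when $H^3(Y,\mathbb{C})=0$. Xu then proved the whole conjecture for pairs with $\kappa(-K_Y)\ge\dim Y-2$, which include these 3-folds \cite{X24}. More recently he proved it for all rationally connected pairs, assuming the existence of good minimal models if the dimension exceeds three \cite{X26}. These arguments rely on a nontrivial anticanonical class. For strict Calabi-Yau manifolds the conjecture has been checked in particular families, for instance in \cite{CO15,GLSW24}, and Lutz showed that it is deformation invariant for 3-folds \cite{Lu24}.

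Here we extend Li's theorem to a class that contains strict Calabi-Yau varieties. Two copies of her 3-fold $Y$, glued along a smooth fiber, deform to a Calabi-Yau double cover of $Y$. We show that the degeneration alone implies the conjecture. No fibration is needed, and the two halves may be different.

\begin{definition}[cf.\ \cite{Ty04}]\label{def:tyurin}
A \emph{Tyurin degeneration} of dimension $n\ge3$ is a flat projective morphism $\cX\to T$ of relative dimension $n$, from a normal variety to a smooth pointed curve $(T,0)$, such that:
\begin{enumerate}
\item $K_\cX\sim0$;
\item the fiber over $0$ is $X_0=V+V'$, where $V$ and $V'$ are distinct rationally connected $\QQ$-Cartier prime divisors with irreducible intersection $B$;
\item $(\cX,X_0)$ is lc, and its lc centers are $V$, $V'$ and $B$.
\end{enumerate}
\end{definition}

The basic case is that $\cX$ is smooth and $X_0$ has simple normal crossings. In general the nearby fibers have canonical singularities. Our main result is the following.

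\begin{theorem}\label{thm:main}
Let $X$ be a very general fiber of a Tyurin degeneration of dimension $3$ or $4$. Let $(Y,\Delta)$ be a Calabi-Yau pair admitting a finite surjection $\phi:\bar X\to Y$, where $\bar X$ is normal and birational to $X$, and $\phi^*(K_Y+\Delta)=K_{\bar X}\sim0$. Then:
\begin{enumerate}
\item $\PsAut(Y,\Delta)$ has a rational polyhedral fundamental domain on $\Mov^+(Y)$;
\item $(Y,\Delta)$ has finitely many SQMs $(Y',\Delta')$ up to isomorphism;
\item for each of them, $\Aut(Y',\Delta')$ has a rational polyhedral fundamental domain on $\Nef^+(Y')$.
\end{enumerate}
\end{theorem}

If $X$ is smooth, we may take $(Y,\Delta)=(X,0)$. For 3-folds, \cite[Theorem 1.1]{Lu24} then removes the generality assumption.

\begin{corollary}\label{cor:def}
Both parts of Conjecture \ref{conj} hold for every smooth Calabi-Yau 3-fold that is deformation equivalent to a smooth fiber of a Tyurin degeneration.
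\end{corollary}

By a \emph{model} of a variety we mean a birationally equivalent projective variety with canonical singularities and $K\sim0$. Theorem \ref{thm:main} follows from a splitting property of ample divisors that is uniform over all models.

\begin{theorem}\label{thm:split}
Let $X$ be as in Theorem \ref{thm:main}, of dimension $n$. There is a constant $v$ with the following property. If $D$ is an ample $\QQ$-divisor on a model of $X$ and $D^n>v$, then there is a nef Cartier divisor $M\not\equiv0$ on that model such that $D-M$ is nef.
\end{theorem}

Besides the minimal model program, we use Looijenga's work on convex cones \cite{Lo14}, Serebrennikov's finiteness theorem \cite{Se26} (which extends one of Szendr\H{o}i \cite{Sz99}), and the unconditional cases of \cite{X26}. The idea of bounding a polarization on an anticanonical divisor by means of a Mori fiber space appears in \cite{Sa21} and in the conic bundle case of \cite{Li23}. The estimate (a) in the proof of Proposition \ref{prop:end} follows an idea of Jiang \cite{J18}.

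\begin{remark}
We do not assume the cone conjecture for $B$, which is itself a Calabi-Yau 3-fold when $n=4$. On the other hand, we prove nothing for $n\ge5$, or for Calabi-Yau varieties with no such degeneration. Passing from Morrison's cones to the effective cones requires that nef rational classes on the SQMs be effective. This is known for rationally connected 3-fold pairs \cite[Corollary 1.6]{X26}. It has been announced in general in \cite{O26}, which we do not use.
\end{remark}

In Section \ref{sec:examples} we recover Li's theorem without the hypothesis on $H^3$, and we give further examples.

\section{Proof of main theorem}

We begin with the two results that reduce Theorem \ref{thm:main} to Theorem \ref{thm:split}.

\begin{theorem}[{\cite[4.1, 4.14, 4.15]{Lo14}}]\label{thm:looijenga}
Let $\mathcal C$ be an open convex cone containing no line, and let $G$ be a group of linear automorphisms preserving $\mathcal C$ and a lattice. The following are equivalent.
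\begin{enumerate}
\item For every $G$-invariant rational lattice $\Lambda$, the extreme points of the convex hull of $\mathcal C\cap\Lambda$ form finitely many orbits.
\item The translates of some polyhedral cone $\Pi\subset\overline{\mathcal C}^+$ cover $\mathcal C$.
\end{enumerate}
In that case $G\Pi=\overline{\mathcal C}^+$, there is a rational polyhedral fundamental domain on $\overline{\mathcal C}^+$, and $G$ is finitely generated.
\end{theorem}

\begin{theorem}[{\cite{Se26}, in the form of \cite[Theorem 2.8]{X26}}]\label{thm:ser}
Let $(Y,\Delta)$ be a Calabi-Yau pair, and consider a projective family of pairs over a base $U$ of finite type. There is a morphism of finite type $U'\to U$ whose image contains every point with fiber isomorphic to $(Y,\Delta)$ in codimension one, such that the family is a product over each connected component of $U'$.
\end{theorem}

\begin{corollary}\label{cor:finite}
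Fix a number $v$. The following classes form finitely many $\PsAut(Y,\Delta)$-orbits in $N^1(Y)$:
\begin{enumerate}
\item the ample Cartier divisors of volume at most $v$ on the SQMs of $Y$;
\item when $Y$ is terminal and $K_Y\sim0$, the pullbacks of the ample Cartier divisors of volume at most $v$ on the models of $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $D$ be such a divisor and put $d=\dim Y$. A fixed multiple of $D$ is very ample \cite{Ko93}. The boundary has bounded degree, because $K+2dD$ is nef. So these polarized pairs lie in a bounded family. In case (2), stratify the base and pass to a simultaneous $\QQ$-factorial terminalization \cite[Proposition 2.9]{X26}. Now apply Theorem \ref{thm:ser}. The numerical class of $D$ is constant on each connected component of $U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:split}]
Let $Y'$ be an SQM of $Y$. Its normalization $\phi':\bar X'\to Y'$ in the function field of $\bar X$ is a model of $X$. Put $e=\deg\phi$. Let $\Lambda\subset N^1(Y')$ be an invariant rational lattice, and choose $k\ge1$ such that $k$ times every Cartier class lies in $\Lambda$.

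Suppose $D\in\Lambda$ is ample and its volume is large in terms of $v$, $e$ and $k$. Apply Theorem \ref{thm:split} to $\phi'^*D/(2ke)$ and take the norm of the resulting divisor. This gives a nef Cartier divisor $M\not\equiv0$ on $Y'$ with $D-2kM$ nef. Then $D\pm kM$ are ample points of $\Lambda$, so $D$ is not an extreme point. Hence the extreme points have bounded volume. Corollary \ref{cor:finite} and Theorem \ref{thm:looijenga} give (3), since a pseudoautomorphism taking an ample class to an ample class is an automorphism.

Now take for $\Lambda$ the lattice of Cartier classes, so that $k=1$. Extreme points exist, so every $Y'$ has an ample Cartier divisor whose volume is bounded independently of $Y'$. Corollary \ref{cor:finite} gives (2).

Finally, the cones $\Nef^+(Y')$ cover the interior of $\Mov(Y)$ by \cite{BCHM10}, and they form finitely many orbits by (2). Choose a fundamental domain in one cone from each orbit. Their sum satisfies condition (2) of Theorem \ref{thm:looijenga}, which gives (1).
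\end{proof}

The rest of this section proves Theorem \ref{thm:split}. We extend $D$ over the degeneration and run the minimal model program with scaling on both halves of the central fiber. Restricting to $B$ gives a concave piecewise linear path of divisor classes, with a Fano fibration at each end. A small integral path lying below it produces $M$. Each end supplies coordinates in which the path is bounded after rescaling, and comparing the two coordinate systems produces the integral path.

We use two standard facts repeatedly.
\begin{itemize}
\item[(F1)] The exceptional locus of a projective birational morphism onto a klt pair is covered by contracted rational curves \cite{HM07}. A model is not uniruled.
\item[(F2)] Let $U\to U'$ be a projective birational morphism of normal varieties, with $(U,\Theta)$ klt and $K_U+\Theta$ relatively numerically trivial. Then every relatively numerically trivial Cartier divisor descends to a Cartier divisor on $U'$, by the basepoint-free theorem \cite[Theorem 3.24]{KM98}.
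\end{itemize}

\begin{lemma}\label{lem:basic}
In a Tyurin degeneration, $(V,B)$ is plt, $K_V+B\sim0$, and $B$ is $\QQ$-Cartier on $V$. The same holds for $V'$. The normal classes of $B$ in $V$ and $V'$ are numerically opposite. Moreover $B$ is canonical, $K_B\sim0$, and $H^1(\cO_B)=H^1(\cO_{X_0})=H^2(\cO_{X_0})=0$.
\end{lemma}

\begin{proof}
Since $V'$ is $\QQ$-Cartier and contains $B$, the pair $(\cX,V)$ is plt and $V$ is normal. The differents on $V$ and on $B$ are integral, as $K_\cX+X_0$ is Cartier. The lc centers on $V$ are lc centers of $(\cX,X_0)$, so adjunction \cite[Chapter 4]{Ko13} gives the assertions on singularities and canonical classes.

Write $V'|_V=aB$ and $V|_{V'}=a'B$. Intersecting with an ample class shows that $a=a'>0$. Now $(V+V')|_B\equiv0$ gives the relation between the normal classes.

Rational connectedness gives $H^i(\cO_V)=0$ for $i>0$. By duality $H^2(\cO_V(-B))=0$, so $H^1(\cO_B)=0$. As $X_0$ is seminormal, the sequence
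\begin{equation}\label{eq:glue}
0\to\cO_{X_0}\to\cO_V\oplus\cO_{V'}\to\cO_B\to0
\end{equation}
is exact, and the remaining vanishings follow.
\end{proof}

A very general fiber is isomorphic as a scheme to the geometric generic fiber $X_{\bar\eta}$ \cite[Lemma 2.1]{V13}. So it suffices to prove Theorem \ref{thm:split} for $X_{\bar\eta}$.

\begin{lemma}\label{lem:model}
Let $D$ be an ample $\QQ$-divisor on a model $\bar X$ of $X_{\bar\eta}$. After a finite base change, we may replace $\cX$ by a Tyurin degeneration with birationally the same $V$, $V'$ and $B$, such that:
\begin{enumerate}
\item there is a birational morphism $X_{\bar\eta}\to\bar X$;
\item the pullback of $D$ extends to a relatively semiample $\QQ$-divisor $\cL$ on $\cX$;
\item the contraction defined by $\cL$ is an isomorphism at the generic points of $V$, $V'$ and $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Definition \ref{def:tyurin} is stable under finite base change, after shrinking $T$. So assume that $\bar X$ and $D$ are defined over the function field of $T$. By \cite[Corollary 1.4.3]{BCHM10} we may make $\cX$ $\QQ$-factorial with terminal generic fiber. This extracts only horizontal divisors, and so changes nothing at the generic point of $B$.

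The pullback of $D$ to $X_\eta$ is big, with ample model $\bar X$. Extend it to a divisor $\mathcal H+\mathcal G$, with $\mathcal H$ relatively ample and $\mathcal G$ effective and horizontal. By \cite{BCHM10} we can run a minimal model program for this divisor, and then map to its ample model. None of these contractions contracts $V$ or $V'$. If an exceptional locus contained $B$, then $B$ would be a component of its intersection with $X_0$, contradicting (F1). So every step is crepant and is an isomorphism at the generic points of the lc centers. The minimal model is the required degeneration.
\end{proof}

From now on, fix a $\QQ$-factorial terminalization $S$ of $B$. It has dimension $2$ or $3$, and $\PsAut(S)=\Bir(S)$. All constants may depend on $S$, but not on $\bar X$ or $D$.

Every model of $S$ is the target of a birational contraction from $S$, and we identify its divisor classes with their pullbacks to $S$. Cartier divisors give integral classes. In $N^1(S)$ we write $P\le P'$ if $P'-P$ is pseudoeffective. We fix a norm on $N^1(S)$. Every interval for the order $\le$ is bounded.

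For a big movable class $P$ and a rational class $Q$, we write $Q\prec P$ if $Q$ and $P-Q$ are both nef on some SQM. By (F2), both then descend to the ample model of $P$. Hence both are nef on every SQM on which $P$ is nef.

A \emph{half} is a projective plt pair $(V,B)$, where $V$ is rationally connected, $B$ is a $\QQ$-Cartier prime divisor birational to $S$, and $K_V+B\sim0$. Then $V$ is canonical and $B$ is a model of $S$. The different is zero, so $V$ is smooth at the codimension one points of $B$.

\begin{lemma}\label{lem:index}
There is an integer $m\ge1$ such that $mD$ is Cartier for every $\QQ$-Cartier Weil divisor $D$ on every model of $S$. For every half $(V,B)$, the divisor $mB$ is Cartier on $V$.
\end{lemma}

\begin{proof}
We find a bound $m_k$ for models $B$ with $k$ crepant exceptional divisors. This suffices, because $k\le\rho(S)$. By (F2) we may assume that $B$ is $\QQ$-factorial. If $k=0$, then $B$ is a smooth surface or a terminal Gorenstein 3-fold, and $m_0=1$ by \cite[Lemma 5.1]{K88}.

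If $k>0$, extract one crepant divisor $E$ by an extremal contraction $g:B'\to B$. There is a contracted curve $\gamma$ with $0<-E\cdot\gamma\le3$. For surfaces take $\gamma=E$. For 3-folds, let $\tilde E$ be the minimal resolution of the normalization of $E$. Then $E|_{\tilde E}$ is $K_{\tilde E}$ plus an effective divisor. So $\tilde E$ is covered by contracted rational curves of anticanonical degree at most $3$, and we take a general one.

Write $g^*D=g_*^{-1}D+aE$. Intersecting with $\gamma$ shows that $(3m_{k-1})!\,a$ is an integer. By (F2) we may take $m_k=(3m_{k-1})!\,m_{k-1}$.

Finally, take the local index one cover of $V$ for the divisor $B$, at a point of $B$. The preimage of $B$ is connected, and it is normal because the pair upstairs is plt. So it is locally irreducible. It follows that the Weil divisor class $B|_B$ has the same local index as $B$.
\end{proof}

We now construct the path. Take $\cX$ and $\cL$ as in Lemma \ref{lem:model}, and put $L=\cL|_V$. Then $L\sim_\QQ A+E$, where $A$ is ample and $E\ge0$ does not contain $B$. Let $\tau>0$ be the largest number for which $L-\tau B$ is pseudoeffective. For $x\in[0,\tau]$ and small $\epsilon,\delta>0$, we have
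\[
\epsilon(L-xB)\sim_{\mathbb R}K_V+(1-\epsilon x-\epsilon\delta)B+\epsilon E+\epsilon(A+\delta B).
\]
This is a klt adjoint divisor whose boundary has a fixed ample part.

By \cite[Corollary 1.1.5]{BCHM10} there are rational numbers $0=x_0<\dots<x_a=\tau$ such that the ample model $V_j$ of $L-xB$ is constant on $(x_{j-1},x_j)$. We take the coarsest such subdivision. With $W_j$ the ample model at $x_j$, there are contractions
\[
V\to W_0\leftarrow V_1\to W_1\leftarrow\cdots\leftarrow V_a\to W_a=:Z.
\]
All are birational except the last, and $\dim Z<n$. By (F1) the divisor $B$ is never contracted by the birational ones, so each $(V_j,B_j)$ is a half. The divisor $B_j$ is ample over $W_j$, and $-B_j$ is ample over $W_{j-1}$. In particular, every curve contracted by $V_j\to W_{j-1}$ lies in $B_j$.

Do the same on $V'$, using primed notation. Put $\ell=(\tau+\tau')/m$, and define $P_t\in N^1(S)$ for $t\in[0,\ell]$ by
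\begin{align*}
P_{(\tau-x)/m}&=(L_j-xB_j)|_{B_j} &&\text{for } x\in[x_{j-1},x_j],\\
P_{(\tau+x)/m}&=(L'_j-xB'_j)|_{B'_j} &&\text{for } x\in[x'_{j-1},x'_j].
\end{align*}
This is a continuous path of effective movable classes, which are big for $0<t<\ell$. The points $x_j$ and $x'_j$ give \emph{nodes} $0=t_0<\dots<t_r=\ell$. The slope $N_k$ on $[t_{k-1},t_k]$ is one of the integral classes $mB_j|_{B_j}$ or $-mB'_j|_{B'_j}$.

\begin{proposition}\label{prop:path}
The path has the following properties.
\begin{enumerate}
\item Each class $N_k-N_{k+1}$ is effective.
\item At an interior node other than $\tau/m$, either the slope changes or the ample model of $P_t$ is not locally constant.
\item $D^n=nm\int_0^\ell\vol(P_t)\,dt$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0<j<a$, and let $p:U\to V_j$ and $q:U\to V_{j+1}$ be a common log resolution. Let $B_U$ be the strict transform of $B$. The divisor $E=q^*B_{j+1}-p^*B_j$ is exceptional and anti-nef over $W_j$. By the negativity lemma \cite[Lemma 3.39]{KM98}, it is effective and its support is a union of fibers over $W_j$. Restricting to $B_U$ proves (1) at this node.

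We have $E\ne0$, since otherwise both maps to $W_j$ would be isomorphisms. As $E\le q^*B_{j+1}$, it contains a whole fiber over the image of $B$. Thus $E|_{B_U}\ne0$. If $B_j=B_{j+1}$, the two normal classes therefore differ. This proves (2).

For $0<x<x_1$, the map $V\dashrightarrow V_1$ is $(L-xB)$-nonpositive, and $L$ comes from $W_0$. So the pullback of $B_1$ exceeds that of $B$ by an effective exceptional divisor. The same is true on $V'$. Lemma \ref{lem:basic} now gives (1) at $\tau/m$.

For (3), integrate the derivative of $\vol(L-xB)=(L_j-xB_j)^n$ on each half, and use $D^n=L^n+L'^n$.
\end{proof}

Let $\beta$ be the ample class on $Z$ whose pullback is $L_a-\tau B_a$. Suppose that $\beta\equiv\sum b_iG_i$, with $b_i>0$ and each $G_i$ a nonzero basepoint-free divisor. Let $u_i$ be the pullback of $G_i$ to $S$, so that $P_0=\sum b_iu_i$. In the same way, write $P_\ell=\sum b'_ju'_j$. Let $m'$ be the order of the torsion subgroup of $\Cl(S)$, which is finite because $H^1(\cO_S)=0$.

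\begin{proposition}\label{prop:assemble}
Let $q_i\le b_i$, $q'_j\le b'_j$ and $\lambda_k\le t_k-t_{k-1}$ be nonnegative integers, divisible by $m'$ and not all zero. Put
\[
Q_k=\sum_i q_iu_i+\sum_{j\le k}\lambda_jN_j.
\]
Suppose that $Q_r=\sum q'_ju'_j$ and that $Q_k\prec P_{t_k}$ for $0<k<r$. Then the conclusion of Theorem \ref{thm:split} holds for $D$.
\end{proposition}

\begin{proof}
Let $\beta_j$ be the ample class on $W_j$ defined by $L-x_jB$. By descending induction we construct Cartier divisors $M_j$ on $W_j$ such that $M_j$ and $\beta_j-M_j$ are nef. Start with $M_a=\sum q_iG_i$.

Given $M_j$, let $g:V_j\to W_j$ be the contraction and let $[t_{k-1},t_k]$ be the interval belonging to $V_j$. Put $\tilde M=g^*M_j+\lambda_kmB_j$. This divisor is Cartier, and
\[
L_j-x_{j-1}B_j-\tilde M\equiv g^*(\beta_j-M_j)+(t_k-t_{k-1}-\lambda_k)mB_j.
\]
Each of these two divisors is a nef divisor plus a nonnegative multiple of $B_j$. Their restrictions to $B_j$ are $Q_k$ and $P_{t_k}-Q_k$, which are nef. So both divisors are nef on $V_j$. Their sum is trivial over $W_{j-1}$, and hence so is $\tilde M$. By (F2) it descends to the required $M_{j-1}$.

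Pull $M_0$ back to $V$, and repeat the construction on $V'$. The two line bundles are numerically equivalent on $B$, because $Q_r=\sum q'_ju'_j$. They are the $m'$-th powers of the bundles obtained by dividing all the data by $m'$. Since $\Pic(B)$ embeds in $\Cl(S)$, they are isomorphic on $B$. By \eqref{eq:glue} they glue to a line bundle $M$ on $X_0$. Both $M$ and $\cL|_{X_0}-M$ are nef, and $M\not\equiv0$.

As $H^2(\cO_{X_0})=0$, the bundle $M$ extends over $\cX$ after an \'etale base change. Nefness passes to $X_{\bar\eta}$, and so does the positivity of the degree of $M$ with respect to an ample class. Finally, $M$ is trivial on the fibers of $X_{\bar\eta}\to\bar X$, so it descends by (F2).
\end{proof}

To control the ends of the path, we need Xu's results in a uniform form.

\begin{theorem}[{\cite[Theorems 1.3, 1.5 and Corollary 1.6]{X26}}]\label{thm:xu}
Consider rationally connected projective klt pairs $(Z,\Delta_Z)$ of dimension at most three with $K_Z+\Delta_Z\sim_\QQ0$. Those with coefficients in a fixed DCC set of rational numbers are log bounded. If $Z$ is $\QQ$-factorial, then its nef $\QQ$-divisors are semiample, and $\Aut(Z,\Delta_Z)$ has a rational polyhedral fundamental domain on $\Nef^e(Z)$.
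\end{theorem}

\begin{lemma}\label{lem:base}
Fix the DCC set in Theorem \ref{thm:xu}. Every ample class on $Z$ is a positive combination of nonzero basepoint-free divisors $G_i$ whose sum is ample of uniformly bounded volume.
\end{lemma}

\begin{proof}
The coefficients lie in a finite set \cite[Theorem 1.5]{HMX14}. By boundedness and Noetherian induction, it suffices to treat a dense open part of one family in which our pairs are dense. Its geometric generic fiber is again such a pair; see \cite[Proposition 2.4]{HX15}.

Let $Z^*$ be a small $\QQ$-factorialization of that fiber. By Theorems \ref{thm:xu} and \ref{thm:looijenga}, there are finitely many basepoint-free divisors on $Z^*$ and a finitely generated group of automorphisms, such that the translates of the cone spanned by the divisors cover $\Nef^e(Z^*)$. After shrinking and a finite base change, $Z^*$, the free linear systems and the generators of the group all spread out over the base. Since $H^1(\cO)=H^2(\cO)=0$ on the fibers, we may also identify the spaces $N^1(Z^*_t)=H^2(Z^*_t,\mathbb R)$ with $N^1(Z^*)$.

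The pullback of an ample class on $Z_t$ is nef and big on $Z^*_t$, and therefore on $Z^*$. So it lies in one of the translated cones. The generators that occur with positive coefficient are trivial over $Z_t$, and descend to it. Their sum is ample. Its volume is at most that of the sum of all the generators.
\end{proof}

\begin{proposition}\label{prop:end}
There are a finite set $\mathcal U\subset N^1(S)$, a finite set $\mathcal I$ of linear maps of order at most two induced by $\Bir(S)$, and a class $H$, with the following property.

Let $(V,B)$ be a half. Let $f:V\to Z$ be a contraction with $\dim Z<n$ and $B$ relatively ample, and put $N=mB|_B$. Every ample class on $Z$ is a positive combination of nonzero basepoint-free divisors $G_i$ such that, after applying one element of $\Bir(S)$:
\begin{enumerate}
\item the pullbacks $u_i$ of the $G_i$ belong to $\mathcal U$;
\item some $\iota\in\mathcal I$ fixes every $u_i$ and satisfies $N+\iota N\le H$.
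\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=f|_B$ and $z=\dim Z$. The letter $C$ denotes various constants.

If $z\le1$, then $Z$ is a point or $\PP^1$. If $z=n-1$, then $h$ has degree two, and half of its branch divisor makes $Z$ a pair as in Theorem \ref{thm:xu}. In the remaining case $n=4$ and $z=2$. Then the general fiber of $h$ is a smooth anticanonical curve on a del Pezzo surface, so it has genus one. Kodaira's canonical bundle formula gives such a pair with coefficients in a fixed DCC set \cite[Theorem 8.1]{PS09}. Thus in all cases we may choose the $G_i$ by Lemma \ref{lem:base}. Put $A=\sum G_i$, so that $A^z\le C$.

\smallskip
\emph{Case 1: $z=n-1$.} Let $\iota$ be the covering involution of $h$. The class $h^*A$ is nef and big on $B$, with bounded volume. By Corollary \ref{cor:finite} we may move it into a finite set. Then the $u_i\le h^*A$ lie in a finite set. So does the action of $\iota$, since a lattice automorphism of the pseudoeffective cone that fixes a given big class has only finitely many possibilities.

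Outside a subset of codimension two in $Z$, the map $f$ is a flat Gorenstein conic bundle. The discriminant formula \cite[\S3]{P18} shows that $-4K_Z-f_*(K_V^2)$ is $\QQ$-linearly equivalent to an effective divisor. The same is true of $K_Z+(z+1)A$, by vanishing on a resolution. So $kA-h_*N$ is $\QQ$-effective for $k=4m(z+1)$.

On an equivariant resolution of $B$, the divisor $N+\iota N-kh^*A$ is nef over $Z$. Its pushforward to the Stein factorization of $h$ is anti-effective up to $\QQ$-linear equivalence. The negativity lemma gives $N+\iota N\le kh^*A$.

\smallskip
In the other cases we take $\iota=1$. The general fiber $F$ of $f$ is a canonical Fano variety of dimension at least two, and $B_F=B\cap F$ is connected and canonical. Both are bounded, with their polarizations by $-K_F$ \cite[Theorem 1.1]{B21}.

\smallskip
\emph{Case 2: $z=0$.} Here $N$ is ample of bounded volume, and Corollary \ref{cor:finite} applies.

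\smallskip
For the last two cases we need estimates over a curve. If $z=1$, put $\Gamma=Z$, $\kappa=2$ and $\sigma=0$. If $z=2$, let $\Gamma$ be a very general member of an ample basepoint-free system on $Z$, and put $\kappa=-K_Z\cdot\Gamma\ge0$ and $\sigma=\Gamma^2$. Let $V_\Gamma$ and $B_\Gamma$ be the preimages of $\Gamma$, and write $F$ for the fiber class on either one. Then
\[
K_{V_\Gamma/\Gamma}+B_\Gamma\equiv\kappa F,\qquad K_{B_\Gamma}\equiv\sigma F.
\]
Define $\mu$ by $(N-\mu F)^{\dim B_\Gamma}=0$ on $B_\Gamma$. We claim:
\begin{itemize}
\item[(a)] $\mu\le C\kappa$.
\item[(b)] If $N-yF$ is pseudoeffective on $B_\Gamma$, then $N-(y-C(1+\sigma))F$ is nef. In particular, $y\le\mu+C(1+\sigma)$.
\end{itemize}

By \cite[Theorem 1.8]{B21} there is a constant $0<\epsilon<1$ with the following property. On $F$ and on $B_F$, any effective divisor numerically equivalent to $\epsilon B$ defines a klt pair. By inversion of adjunction, $(F,(1-\epsilon)B_F+\epsilon\Theta)$ is then klt for every effective $\Theta\equiv B_F$ that does not contain $B_F$. We also recall that a relatively ample divisor over a curve is big if its top self-intersection is positive, because $h^0\ge\chi$ for its large multiples.

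To prove (a), suppose that $B_\Gamma-yF$ has positive top self-intersection on $V_\Gamma$, where $y>0$ is rational. In an effective representative, the coefficient of $B_\Gamma$ is less than one. Removing this component and rescaling gives an effective $\Theta\sim_\QQ B_\Gamma-y'F$, with $y'\ge y$, that does not contain $B_\Gamma$. We have
\[
K_{V_\Gamma/\Gamma}+(1-\epsilon)B_\Gamma+\epsilon\Theta\equiv(\kappa-\epsilon y')F,
\]
and this pair is klt over the generic point of $\Gamma$. In the canonical bundle formula the discriminant is effective and the moduli part is nef \cite{A04}. Hence $y\le\kappa/\epsilon$. The supremum of the numbers $y$ with positive top self-intersection is $\mu\dim F/(m(\dim F+1))$, so (a) follows.

To prove (b), we may assume that $y$ is rational. Choose an effective $\Theta\equiv N-(y-1)F$. The non-lc locus of $(B_\Gamma,\epsilon\Theta/m)$ lies in fibers, on which $\Theta$ is ample. By the cone theorem and the bound on lengths for arbitrary pairs \cite[Theorem 1.1]{F11}, the divisor $K_{B_\Gamma}+\epsilon\Theta/m+6F$ is nef. This gives (b).

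\smallskip
\emph{Case 3: $z=1$.} The class $N-(\mu-1)F$ is big. By (b) there is an integer $k$ with $\mu-C\le k\le\mu$ such that $N^\circ=N-kF$ is ample and $N^\circ-F$ is nef. The volume of $N^\circ$ is bounded, so we may move it into a finite set. Then $F\le N^\circ$, and (a) gives $N\le CN^\circ$.

\smallskip
\emph{Case 4: $n=4$ and $z=2$.} Let $e\le9m$ be the degree of $N$ on a general fiber of $h$, and put $\cE=h_*\cO(N)$, of rank $e$. Let $S'\to B$ be a $\QQ$-factorial terminalization. Over the complement of a finite subset of $Z$, the Wronskian along the fibers is a nonzero section of
\[
eN+\tbinom e2K_{S'/Z}-h^*\det\cE.
\]
Let $\Sigma$ be the horizontal part of its divisor. On the generic fiber $\Sigma\sim eN$.

Take $\Gamma\in|A|$, so that $\kappa$ and $\sigma$ are bounded. Riemann-Roch on $B_\Gamma$ gives
\[
\deg\cE|_\Gamma=e\mu-\tfrac12e\kappa+\chi(\cO_{B_\Gamma})\ge e\mu-C.
\]
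By (b), $\Sigma-yF$ is not pseudoeffective on $S'_\Gamma$ for $y\ge C$. For a general member $R$ of a free linear system on a $d$-fold and an integer $y\ge0$, the restriction sequences give
\[
\vol(D)\le\vol(D-yR)+dy\vol(D|_R).
\]
Apply this first with $R=F$ on $S'_\Gamma$, and then with $R=S'_\Gamma$ on $S'$. It follows that the big divisor $\Sigma+h^*A$ has bounded volume.

By Lemma \ref{lem:index} and Corollary \ref{cor:finite}, we may move the class $P$ pulled back from its ample model into a finite set. Each $u_i$ is at most $P$. Each component of $\Sigma$ is either at most $P$ or is contracted on the ample model, and there are at most $e^2$ components counted with multiplicity. So we may assume that $e$, the $u_i$ and the class of $\Sigma$ are fixed. Then $Z$ is fixed too, as the ample model of $\sum u_i$. We compute on one fixed SQM with a morphism $h:S''\to Z$.

The class $N-\Sigma/e$ is represented by a vertical divisor, and $N+kh^*A$ is movable for $k\gg0$. The klt surface $Z$ is $\QQ$-factorial. If a prime divisor $E$ dominates a curve $\gamma\subset Z$, then $0\le N\cdot E\cdot h^*A\le e\,\gamma\cdot A$. Only finitely many curves $\gamma$ are dominated by more than one divisor. So Zariski's lemma lets us write
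\[
N=N^\circ+h^*G+W,
\]
where $N^\circ$ is bounded, $G\in N^1(Z)$, and $W$ is supported on the finitely many divisors $E_i$ contracted to points.

Fix an ample class $R$ on $S''$. From $N\cdot E_i\cdot R\ge0$ we get $W\cdot E_i\cdot R\ge-C$. The matrix $(E_i\cdot E_j\cdot R)$ is negative definite with nonnegative off-diagonal entries, so its inverse has nonpositive entries. Hence the coefficients of $W$ are bounded above.

Finally, for every $\Gamma$ as above, $S''_\Gamma$ is the minimal resolution of $B_\Gamma$. Therefore
\[
2e\mu=(N^\circ)^2\cdot h^*\Gamma+2e\,G\cdot\Gamma.
\]
By (a), $G\cdot\Gamma\le CA\cdot\Gamma$ for every ample class $\Gamma$. So $CA-G$ is pseudoeffective, and $N$ is bounded above by a fixed class.
\end{proof}

Suppose now that Theorem \ref{thm:split} fails. Take a sequence of counterexamples with $D^n\to\infty$, and form their paths. We suppress the index, and pass to subsequences freely.

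Apply Proposition \ref{prop:end} at both ends. This gives two identifications of the space containing each path with $N^1(S)$, which we call the \emph{left} and \emph{right coordinates}. They differ by an element of $\Bir(S)$ that varies along the sequence. We may assume that the $u_i$ and $\iota$ are constant in the left coordinates, and that the $u'_j$ and $\iota'$ are constant in the right coordinates.

Put $s=\max\{\ell,b_i,b'_j\}$. Let $\bar\ell$, $\bar b_i$ and $\bar b'_j$ be the limits of $\ell/s$, $b_i/s$ and $b'_j/s$; they are not all zero. Concavity gives $P_t\le P_0+tN_1$, and so in the left coordinates
\begin{equation}\label{eq:upper}
P_t+\iota P_t\le2P_0+tH.
\end{equation}
By symmetry, $P_t=O(s)$ in both coordinate systems. Proposition \ref{prop:path}(3) then shows that $s\to\infty$.

Call a sequence of integral classes \emph{common} if it is bounded in both coordinate systems. We may take it to be constant in both. A fixed real combination of common classes is then pseudoeffective in one system exactly when it is so in the other. The $u_i$ with $\bar b_i>0$ are common, because $b_iu_i\le P_0$. So are the $u'_j$ with $\bar b'_j>0$. Put
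\[
p=\sum\bar b_iu_i,\qquad p'=\sum\bar b'_ju'_j.
\]

\begin{proposition}\label{prop:limit}
In the left coordinates, $P_{\theta\ell}/s$ converges uniformly for $\theta\in[0,1]$ to a piecewise linear path $\bar P(\theta)$ in $\Mov^e(S)$ from $p$ to $p'$. Moreover:
\begin{enumerate}
\item for each $\epsilon>0$, eventually $P_{\theta\ell}-(1-\epsilon)s\bar P(\theta)$ is effective for all $\theta$;
\item if $\bar\ell=0$, then $\bar P$ is constant;
\item if $\bar\ell>0$, then every $\theta$ outside a finite set has a neighborhood over which the slope of $P_t$ is eventually equal to $\bar P'(\theta)/\bar\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J_k$ be the nonzero drops in slope, occurring at times $\theta_k\ell$. They are effective integral classes. With $g(\theta,\theta')=\min(\theta,\theta')(1-\max(\theta,\theta'))$, we have
\begin{equation}\label{eq:green}
P_{\theta\ell}=(1-\theta)\sum b_iu_i+\theta\sum b'_ju'_j+\ell\sum g(\theta,\theta_k)J_k.
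\end{equation}
Every term on the right is effective.

\smallskip
\emph{Suppose that $\bar\ell>0$.} We have $N_1\ge-P_0/\ell$, because $P_0+\ell N_1\ge P_\ell\ge0$. Applying $\iota$ and Proposition \ref{prop:end} gives $N_1\le H+P_0/\ell$. Any slope $N$ at a time $t<\ell$ satisfies $-P_t/(\ell-t)\le N\le N_1$. So for each $\epsilon>0$, the slopes on $[0,(1-\epsilon)\ell]$ are bounded in the left coordinates. Likewise the slopes on $[\epsilon\ell,\ell]$ are bounded in the right coordinates.

In particular the number of the $J_k$ is bounded. Assume that it is constant and that $\theta_k\to\bar\theta_k$. The $J_k$ with $0<\bar\theta_k<1$ are common. Define
\begin{gather*}
\bar P(\theta)=(1-\theta)p+\theta p'+\bar\ell\sum_{0<\bar\theta_k<1}g(\theta,\bar\theta_k)J_k,\\
E=\sum_{\bar b_i=0}b_iu_i+\ell\sum_{\bar\theta_k=0}\theta_kJ_k,\qquad
E'=\sum_{\bar b'_j=0}b'_ju'_j+\ell\sum_{\bar\theta_k=1}(1-\theta_k)J_k.
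\end{gather*}
Then $E=o(s)$ in the left coordinates and $E'=o(s)$ in the right coordinates. The main point is that $E'$ is also small in the left coordinates.

Fix $\theta\in(0,1)$ different from all the $\bar\theta_k$. The slope $N$ at $\theta\ell$ is common. Differentiating \eqref{eq:green} shows that, in both coordinate systems,
\[
(E'-E)/s\longrightarrow w:=\bar\ell N-\bar P'(\theta),
\]
which is a fixed combination of common classes. The left coordinates give $w\ge0$, and the right coordinates give $w\le0$. Hence $w=0$. This proves (3), and shows that $E'=o(s)$ in the left coordinates.

The terms of \eqref{eq:green} omitted from $\bar P$ lie between $0$ and $E+E'$, so we get uniform convergence. Assertion (1) follows term by term, since $g(\theta,\theta_k)/g(\theta,\bar\theta_k)\to1$ uniformly on $(0,1)$ when $0<\bar\theta_k<1$.

\smallskip
\emph{Suppose that $\bar\ell=0$.} The inequality \eqref{eq:upper} and its analogue at the right end give
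\[
p'+\iota p'\le2p,\qquad p+\iota'p\le2p',\qquad\iota p=p,\qquad\iota'p'=p'.
\]
Here $\iota'$ is transported to the left coordinates using any one index of the sequence. So $p$ and $p'$ lie in the relative interior of the same face $\Phi$ of the pseudoeffective cone, and both involutions preserve $\Phi$.

On this relative interior consider the characteristic function $\varphi(x)=\int_{\Phi^\vee}e^{-\langle x,\xi\rangle}d\xi$, where the dual cone is taken with respect to the span of $\Phi$. It is strictly convex, and strictly decreasing for the order defined by $\Phi$. It is invariant under both involutions, as they have determinant $\pm1$ on that span. Thus
\[
\varphi(p)\le\varphi\bigl(\tfrac12(p'+\iota p')\bigr)\le\varphi(p')\le\varphi\bigl(\tfrac12(p+\iota'p)\bigr)\le\varphi(p).
\]
Equality throughout forces $\iota p'=p'$ and $p=p'$.

Put $\bar P(\theta)=p$. Then (1) follows from \eqref{eq:green}. Any limit $q$ of classes $P_t/s$ therefore satisfies $q\ge p$, and hence $\iota q\ge p$. By \eqref{eq:upper} we also have $q+\iota q\le2p$. So $q=p$, which proves uniform convergence.

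In both cases $\bar P(\theta)$ is effective and is a limit of movable classes.
\end{proof}

The last ingredient turns small effective errors into nefness.

\begin{lemma}\label{lem:subtract}
For each SQM $S'$ of $S$ there is a $\delta>0$ with the following property. Let $P=\lambda Q+R+E$ be big and movable, with $\lambda>0$ rational. Suppose that on $S'$ the divisor $Q$ is nef and Cartier, $R$ is semiample, and $E$ is effective with $\|E\|\le\delta\lambda$. Then $\frac12\lambda Q\prec P$.
\end{lemma}

\begin{proof}
On a fixed resolution of $S'$, the multiplicities of an effective divisor are bounded by a constant times its degree. So for small $\delta$, and a general representative of $R$, the boundary $\Theta=14(E+R)/\lambda$ is klt. Run a minimal model program for
\[
K_{S'}+\Theta+7Q\equiv\tfrac{14}\lambda\bigl(P-\tfrac12\lambda Q\bigr).
\]
Each ray to be contracted is $(K+\Theta)$-negative, of length at most $6$. So it is $Q$-trivial, and $Q$ stays nef and Cartier. The steps are therefore $P$-negative, and they are small because $P$ is movable. In dimension at most three the program terminates. On the final SQM, both $Q$ and $P-\frac12\lambda Q$ are nef.
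\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
We keep the sequence of counterexamples and work in the left coordinates.

First suppose that $\bar\ell>0$. By the geography of log models \cite[Theorem 3.4]{SC11} and log abundance in dimension at most three, we may subdivide $[0,1]$ into segments $I_1,\dots,I_c$ such that over $I_j$ the path $\bar P$ is linear and semiample on a single SQM $S_j$. Include among the endpoints the finite set of Proposition \ref{prop:limit}(3) and the limit of $\tau/(m\ell)$.

Let $p=p_0,\dots,p_c=p'$ be the values of $\bar P$ at the endpoints. Then $p_j-p_{j-1}$ is a positive multiple of an integral class $N^{(j)}$, which is eventually the slope of $P_t$ over the middle of $I_j$. Write each $p_j$ as a positive combination of the pullbacks $D_{jk}$ of very ample divisors on its ample model. The $D_{jk}$ are basepoint-free on each SQM on which $p_j$ is nef.

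Consider the following equations for classes $\hat Q_0,\dots,\hat Q_c$:
\[
\hat Q_0=\sum_{\bar b_i>0}q_iu_i,\quad
\hat Q_j=\hat Q_{j-1}+\hat\lambda_jN^{(j)},\quad
\hat Q_c=\sum_{\bar b'_j>0}q'_ju'_j,\quad
\hat Q_j=\sum_ka_{jk}D_{jk}.
\]
They are linear and homogeneous with rational coefficients. Taking $\hat Q_j=p_j$ gives a real solution in which all the $q_i$, $q'_j$, $\hat\lambda_j$ and $a_{jk}$ are positive. So there is a solution in positive integers divisible by $m'$. Fix one.

There is a rational $\gamma>0$ such that $\bar P(\theta)-\gamma\hat Q_i$ is semiample on $S_j$, whenever $\theta$ lies in the closed half of $I_j$ adjacent to the endpoint $p_i$. Let $\epsilon>0$ be small and fixed. By Proposition \ref{prop:limit}, eventually
\[
P_{\theta\ell}=(1-\epsilon)s\bar P(\theta)+E_\theta
\]
for all $\theta$, with $E_\theta$ effective of norm $O(\epsilon s)$. Apply Lemma \ref{lem:subtract} with $\lambda=\lfloor\gamma s/2\rfloor$. As $s\to\infty$, eventually
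\begin{equation}\label{eq:below}
4\hat Q_i\prec P_{\theta\ell}\qquad\text{for all such $i$ and $\theta\in(0,1)$.}
\end{equation}

Let $t$ be $\ell$ times the midpoint of $I_j$. There \eqref{eq:below} holds for both $i=j-1$ and $i=j$. For $|y|\le2$, the class
\[
P_{t+y\hat\lambda_j}=P_t+y(\hat Q_j-\hat Q_{j-1})
\]
is therefore ample on the ample model of $P_t$. By Proposition \ref{prop:path}(2), the interval $[t,t+\hat\lambda_j]$ contains no node. These $c$ intervals are eventually disjoint.

Let $\lambda_k$ be the total length of those that lie in $[t_{k-1},t_k]$. Then each class $Q_k$ of Proposition \ref{prop:assemble} is the $\hat Q_i$ attached to the half-segment containing $t_k/\ell$. By \eqref{eq:below}, $Q_k\prec P_{t_k}$ for $0<k<r$. Eventually we also have $q_i\le b_i$ and $q'_j\le b'_j$. So Proposition \ref{prop:assemble} applies, which is a contradiction.

If $\bar\ell=0$, then $\bar P$ is the constant semiample class $p=p'\ne0$. The same argument applies with $c=0$ and all $\lambda_k=0$. This completes the proofs of Theorems \ref{thm:split} and \ref{thm:main}.
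\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Anticanonical fibrations and their doubles]\label{ex:double}
Let $Y$ be a smooth projective rationally connected variety of dimension $3$ or $4$. Let $f:Y\to\PP^1$ have connected fibers, with $-K_Y=f^*\cO(1)$. Choose a coordinate $x$ on $\PP^1$ such that the fiber $F_0$ is smooth.

Pull $Y$ back along the double covers $w^2=x^2-t$ of $\PP^1$. Near $t=0$ the total space is smooth with trivial canonical class. The central fiber consists of two copies of $Y$ glued along $F_0$, so this is a Tyurin degeneration. Theorem \ref{thm:main} applies to its very general fiber $X$, and to the quotient pair
\[
\bigl(Y,\tfrac12F_{\sqrt t}+\tfrac12F_{-\sqrt t}\bigr).
\]
By Theorem \ref{thm:looijenga}, the conclusions also hold for the larger groups $\Aut(Y)$ and $\PsAut(Y)$. In dimension four, $Y$ lies outside the range of \cite{X24}, and we do not assume the existence of good minimal models for 4-folds.
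\end{example}

\begin{example}[Mirrors of Fano 3-folds]
Let $Y$ be a K3-fibered 3-fold as in \cite{Li23}. Then $-K_Y$ is nef and $\chi(\cO_Y)=1$. By the decomposition theorem of \cite{CH19}, either $Y$ is rationally connected, or it is the quotient of the product of a K3 surface and $\PP^1$ by a free involution. The second case is settled directly in the last example of \cite{Li23}.

In the first case Example \ref{ex:double} applies. We also have $\Mov^+(Y)=\Mov^e(Y)$, because nef $\QQ$-divisors on the SQMs are semiample. So $\Mov^e(Y)$ has a rational polyhedral fundamental domain, and its faces of every dimension form finitely many orbits. This recovers Li's theorem with no condition on $H^3$, in the strong form first obtained in \cite{X24}.

In addition, Corollary \ref{cor:def} gives the cone conjecture for the Calabi-Yau double $X$ and all its smooth deformations. Li shows that the generic fiber of $f$ has infinite automorphism group for the mirrors of $92$ of the $105$ families of Fano 3-folds. These automorphisms lift to pseudoautomorphisms of $X$, so in these cases $\Mov(X)$ is not rational polyhedral.
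\end{example}

\begin{example}[Unequal halves]
Let $V$ and $V'$ be smooth rationally connected varieties of the same dimension $3$ or $4$. Suppose they contain the same smooth connected anticanonical divisor $B$, with dual normal bundles, and that $V\cup_BV'$ is projective. By Kawamata and Namikawa \cite{KN94}, this union has a smoothing with smooth total space. Theorem \ref{thm:main} applies to the very general Calabi-Yau variety obtained in this way. In dimension three, Corollary \ref{cor:def} applies to all of them.

For instance, let $W$ be a smooth projective variety of dimension $4$ or $5$ with $-K_W=D_1+D_2$, where both $D_i$ are basepoint-free. Suppose that general members of the $|D_i|$ are rationally connected and have connected nonempty intersection. Degenerate an anticanonical hypersurface to $D_1\cup D_2$ in a general pencil, and blow up $D_1$ in the total space. The result is a Tyurin degeneration. No assumption is needed on the cones of $W$, or on the restriction map from $N^1(W)$ to the hypersurface.
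\end{example}

\end{document}
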